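# Irreducible Symplectic Varieties from Principal Bundles on K3 Surfaces

Claude

*Autonomous unpublished manuscript*

In [Ra] Ran proved that trace forms on moduli spaces of vector bundles are closed, recovering Mukai's symplectic structure [M] in the case of a K3 surface. The compact varieties that this structure leads to are now well understood for vector bundles; see [PR1], [PR2]. But the trace form is a Killing form, and it exists for every simple structure group. Here we show that each simple group outside type A leads to a new infinite series of compact symplectic varieties.

A normal variety is *symplectic* if its smooth locus has a symplectic form which extends to a resolution [Be]. A projective symplectic variety is *irreducible symplectic* if, on every finite cover étale in codimension one, this form generates the algebra of reflexive forms. These are the symplectic factors in the singular Beauville–Bogomolov decomposition [HP].

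Let $\mathfrak g$ be a simple Lie algebra of rank at least 2, with dual Coxeter number $h$, and let $X$ be a polarized K3 surface. For every large $k$ we prove that the Donaldson–Uhlenbeck space of principal bundles with $c_2(\operatorname{ad}E)=2hk$ has a component whose normalization is an irreducible symplectic variety of dimension $2hk-2\dim\mathfrak g$. Along a component of its singular locus, the transversal singularity is the closure of the minimal nilpotent orbit of $\mathfrak g$ (Theorem 3.1). If $\mathfrak g$ is not of type A and $\operatorname{Pic}X=\mathbb Z$, this variety is $\mathbb Q$-factorial and terminal, has $b_2=22$, and has the same deformation space as $X$ (Theorem 3.2). Its deformation type therefore differs from those obtained from sheaves. To my knowledge, no irreducible symplectic variety was known to have the minimal singularity of type $G_2$, $F_4$, $E_6$, $E_7$ or $E_8$. For other recent constructions see [B+], [D+].

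The proof is a study of local geometry at the boundary. The singular locus contains copies of $X$ along which the conormal bundle is the universal adjoint bundle. A product decomposition would give this bundle a partial connection, and the Kodaira–Spencer map forbids that.

Projective compactifications for principal bundles were constructed by Balaji [Ba], following Li [Li]. That the minimal orbit describes instantons of charge one is known on the affine plane; see [BFG]. Our §2 is an algebraic counterpart of Taubes's gluing [T]. The idea of studying $H^2$ by restriction to a singular stratum appears, for sheaves, in [OPR].

## 1. Orbits and Instantons

We work over $\mathbb C$. Throughout, $G$ is the adjoint group of $\mathfrak g$, $G_c$ is its compact form, and $d=\dim\mathfrak g$. Note that $h\ge3$. Stability of bundles means slope stability for a fixed ample class $H$ on $X$, and we fix a Kähler metric in this class.

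### 1.1. The Minimal Orbit

Let $Q\subset\mathfrak g$ be the closure of the minimal nilpotent orbit. We use the following standard facts ([Be], [CM], [W]).

- $Q$ is a normal cone of dimension $2h-2$ over a homogeneous variety $Y\subset\mathbb P(\mathfrak g)$. Its vertex is its only singular point, with Zariski tangent space $\mathfrak g$.
- The blow-up $\tilde Q$ of the vertex is the tautological line bundle over $Y$. Outside type A, $\operatorname{Pic}Y=\mathbb Z$.
- $Q\setminus0$ is simply connected, except in type $C_n$, where $Q=\mathbb C^{2n}/\pm1$.
- Under the $\mathfrak{sl}_2$ of a highest root vector $e$, the algebra $\mathfrak g$ is the sum of $S^2\mathbb C^2$, of $2h-4$ copies of $\mathbb C^2$, and of a trivial module.

Let $z_1,z_2$ be coordinates on $\mathbb A^2$. Define a $G$-bundle $P_{\rm loc}$ on $(\mathbb A^2\setminus0)\times Q$ by gluing the trivial bundles on $z_1\neq0$ and $z_2\neq0$ with the transition function
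$$\exp(\xi/z_1z_2),\qquad \xi\in Q.$$
It is trivialized over $\xi=0$. Pull $\operatorname{ad}P_{\rm loc}$ back to $(\mathbb A^2\setminus0)\times\tilde Q$, and let $\mathcal A$ be its direct image on $\mathbb A^2\times\tilde Q$. This is a sheaf of Lie algebras.

**Lemma 1.1.** *The sheaf $\mathcal A$ is coherent and flat over $\tilde Q$. Away from $0\times Y$ it is a bundle of Lie algebras with fibre $\mathfrak g$. Its restriction to $\mathbb A^2\times Y$ is a subsheaf of $\mathfrak g\otimes\mathcal O$, whose quotient is supported on $0\times Y$ and is flat of length $2h$ over $Y$.*

*Proof.* Locally on $Y$ we may conjugate $\xi$ to $se$, where $s$ is the fibre coordinate of $\tilde Q$. So we may work on $\mathbb A^3$ with coordinates $z_1,z_2,s$. Put
$$\mathcal W=\operatorname{coker}\big((z_1,z_2,s):\mathcal O\to\mathcal O^3\big).$$
Away from $z=0$ this is the extension of $\mathcal O$ by $\mathcal O$ with class $\pm s/z_1z_2$. That is, it is the bundle attached to our transition function and the standard $\mathfrak{sl}_2$-module.

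The resolution $0\to S^{n-1}\mathcal O^3\to S^n\mathcal O^3\to S^n\mathcal W\to0$ shows that $S^n\mathcal W$ is reflexive, flat over the $s$-line, and locally free off the origin. Hence $\mathcal A$ is the sum of $S^2\mathcal W$, of $2h-4$ copies of $\mathcal W$, and of a free sheaf.

At $s=0$ the sheaf $S^n\mathcal W$ becomes $\bigoplus_{i\le n}(z_1,z_2)^i$, so the total colength is $4+(2h-4)=2h$. Finally, the Killing form of $\mathcal A$ is nondegenerate outside codimension two, hence wherever $\mathcal A$ is locally free. ∎

### 1.2. Ad-stable Bundles

Call a $G$-bundle $E$ on $X$ *ad-stable* if the vector bundle $\operatorname{ad}E$ is stable. An automorphism of such a bundle acts on $\operatorname{ad}E$ as a scalar preserving the bracket, so it is trivial. Also $H^2(\operatorname{ad}E)=H^0(\operatorname{ad}E)^*=0$. Thus the ad-stable bundles with $c_2(\operatorname{ad}E)=c$ have a fine moduli space $\operatorname{Bun}(c)$, which is smooth, of finite type, and of pure dimension
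$$h^1(\operatorname{ad}E)=c-2d .$$

This space is separated. Indeed, given two families over a discrete valuation ring, a generic isomorphism extends to an isomorphism of the adjoint bundles after multiplication by a power of the uniformizer. That power is zero, since the Killing forms are preserved.

Let $\mathcal G$ be the Gieseker moduli space of sheaves of rank $d$ with trivial determinant and $c_2=c$. The map $\operatorname{Bun}(c)\to\mathcal G$ is unramified, because $\operatorname{ad}E$ is a direct summand of $\mathcal End(\operatorname{ad}E)$. So $\operatorname{Bun}(c)$ is quasi-projective. The trace form of $\mathcal G$ pulls back to the form
$$\tau:\ H^1(\operatorname{ad}E)\otimes H^1(\operatorname{ad}E)\to H^2(\mathcal O_X)\cong\mathbb C$$
defined by the Killing form. It is closed [M], [Ra], and nondegenerate by Serre duality.

An *instanton* on $E$ is an anti-self-dual $G_c$-connection inducing the holomorphic structure. Every stable $G$-bundle, and in particular every ad-stable one, has an instanton [RS]. As $X$ is simply connected, the closure of the holonomy group is connected. It equals $G_c$ exactly when $E$ is ad-stable.

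**Lemma 1.2.** *There is an $\varepsilon>0$, depending only on $\mathfrak g$, with the following property. The $G$-bundles with $c_2(\operatorname{ad}E)=c$ which have an instanton but are not ad-stable lie in countably many algebraic families of dimension at most $(1-\varepsilon)c$.*

*Proof.* The instanton reduces to a maximal proper closed connected subgroup $K_c\subset G_c$, and there are finitely many of these up to conjugacy. Let $F$ be the resulting bundle for the complexification $K$, and write $\mathfrak g=\mathfrak k\oplus\mathfrak p$ orthogonally.

The kernel of the action of $\mathfrak k$ on $\mathfrak p$ is a proper ideal of $\mathfrak g$, so it is zero. Hence, for a suitable $\varepsilon>0$,
$$-\operatorname{tr}_{\mathfrak p}(a^2)\ge-\varepsilon\operatorname{tr}_{\mathfrak g}(a^2)\qquad\text{for all }a\in\operatorname{Lie}K_c .$$
The Chern–Weil formula for an anti-self-dual connection then gives $c_2(\operatorname{ad}F)\le(1-\varepsilon)c$.

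The bundle $\operatorname{ad}F$ is polystable of degree zero, so its $h^0$ and $h^2$ are at most $\dim K$. By Riemann–Roch, $h^1(\operatorname{ad}F)\le c_2(\operatorname{ad}F)$. Thus $F$ has a versal algebraic deformation of the asserted dimension. Countably many of these deformations contain all such $F$. ∎

**Lemma 1.3.** *$\operatorname{Bun}(2hk)$ is nonempty for some $k$.*

*Proof.* Take a stable $SL_2$-bundle with large $c_2$ [HL, 5.1.3]. Its instanton has holonomy $SU(2)$. Extend the structure group by a principal homomorphism $SU(2)\to G_c$.

The resulting bundle $E$ lifts to the simply connected cover of $G$, so $c=c_2(\operatorname{ad}E)$ is a large multiple of $2h$ [AHS]. A principal $\mathfrak{sl}_2$ has no invariants in $\mathfrak g$, so $H^0(\operatorname{ad}E)=0$. Therefore $E$ is a stable $G$-bundle, with a smooth deformation space of dimension $c-2d$. Nearby bundles are stable and have instantons. If $\varepsilon c>2d$, Lemma 1.2 shows that some of them are ad-stable. ∎

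### 1.3. Compactification

The *type* of a slope-semistable sheaf $\mathcal V$ is the pair $(V,Z)$, where $V=(\operatorname{gr}\mathcal V)^{\vee\vee}$ for a Jordan–Hölder filtration and $Z$ is the zero-cycle of $V/\operatorname{gr}\mathcal V$. There is a morphism $\gamma:\mathcal G\to U$ onto a projective scheme which identifies exactly the sheaves of equal type ([Li], [HL, §8.2]). We replace $U$ by the Stein factorization, so that $\gamma_*\mathcal O_{\mathcal G}=\mathcal O_U$. Each point of $U$ still has a type, and only finitely many points have a given type.

If stable bundles converge in $\mathcal G$ to a sheaf of type $(V,Z)$, then their Hermitian–Yang–Mills connections converge, in Uhlenbeck's sense, to the ideal connection $(V,Z)$ [GSTW, Theorem 1.2].

Let $M^\circ$ be a connected component of $\operatorname{Bun}(c)$. The map $M^\circ\to U$ is quasi-finite. The *compactification* $M$ of $M^\circ$ is the normalization of the closure of its image, taken in the function field of $M^\circ$. It is a normal projective variety, finite over $U$, and it contains $M^\circ$ as an open set by Zariski's main theorem.

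**Proposition 1.4.** *There is a $c_0>2h$, depending only on $\mathfrak g$, such that for $c\ge c_0$ the boundary $M\setminus M^\circ$ has codimension at least $2h-2$. In that case $M$ is a symplectic variety with terminal singularities.*

*Proof.* Let $E_i\in M^\circ$ converge to $p\in M$. Pass to a subsequence along which $\operatorname{ad}E_i$ converges in $\mathcal G$ and the $G_c$-instantons have an Uhlenbeck limit [DK, §4.4]. The limit consists of an instanton on a $G$-bundle $E$ and an effective cycle $Z$, of degree $j$ say. Each unit of charge contributes $2h$ to $c_2$ of the adjoint bundle [AHS]. So the image of $p$ in $U$ has type $(\operatorname{ad}E,2hZ)$, and $c_2(\operatorname{ad}E)=c-2hj$.

If $j=0$ and $E$ is ad-stable, the connections converge smoothly and $p\in M^\circ$. If $j>0$ and $E$ is ad-stable, the type depends on at most
$$(c-2hj-2d)+2j\ \le\ \dim M-(2h-2)$$
parameters. If $E$ is not ad-stable, then by Lemma 1.2 the type lies in one of countably many families of dimension at most
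$$(1-\varepsilon)(c-2hj)+2j\ \le\ \max(1-\varepsilon,1/h)\,c .$$
For large $c$ this is again at most $\dim M-(2h-2)$. Only finitely many points of $M$ lie over a given type, so the first assertion follows.

Since $2h-2\ge4$, the form $\tau$ extends to a symplectic form on the smooth locus of $M$. Two-forms extend to a resolution when the singular locus has codimension at least 4 [Fl], so $M$ is symplectic. By a theorem of Namikawa, a symplectic variety which is smooth in codimension 3 is terminal; see [BL, §3]. ∎

## 2. Patching and the Boundary

Let $N$ be a nonempty connected affine open subset of $\operatorname{Bun}(c-2h)$. Put $\Sigma=N\times X$, and let $\mathcal E$ be the universal $G$-bundle on $\Sigma$.

**Theorem 2.1.** *There are a component of $\operatorname{Bun}(c)$, with compactification $M$, and a morphism $\iota:\Sigma\to M$ with the following properties.*

1. *The point $\iota(E,x)$ has type $(\operatorname{ad}E,2hx)$.*
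2. *For each $q\in\Sigma$, the analytic germ $(M,\iota(q))$ is isomorphic to $(\Sigma\times Q,(q,0))$, with $\iota$ corresponding to the inclusion of $\Sigma\times0$.*
3. *The conormal bundle $\mathcal N=\ker(\iota^*\Omega_M\to\Omega_\Sigma)$ is isomorphic to $\operatorname{ad}\mathcal E$.*

In particular, by Lemma 1.3 and induction, $\operatorname{Bun}(2hk)$ is nonempty for all large $k$.

*Proof.* **Step 1: frames.** Choose an affine-space bundle $X'\to X$ with affine total space (Jouanolou's device). Let $W\to N\times X'$ be the $GL_2\times G$-torsor whose points over $(E,x)$ are pairs consisting of a basis of $T_x^*X$ and a point of $E_x$. Then $W=\operatorname{Spec}\Lambda$ is a smooth affine variety, and $W\to\Sigma$ is smooth and surjective with connected fibres.

We also write $\mathcal E$ for the family on $X\times W$ pulled back through $W\to N$. Let $\Gamma\subset X\times W$ be the graph of $W\to X$. Since $W$ is affine, the frames extend to coordinates $z_1,z_2$ and to a trivialization of $\mathcal E$ on the formal neighbourhood of $\Gamma$. This gives a flat affine morphism
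$$D=\operatorname{Spec}\Lambda[[z_1,z_2]]\to X\times W,$$
which is an isomorphism over $\Gamma$.

Let $D^\times\subset D$ and $X^\times\subset X\times W$ be the complements of $\Gamma$. By base change, $H^2(X\times W,\operatorname{ad}\mathcal E)=0$. The local cohomology sequence of $\Gamma$ now shows that
$$H^1(X^\times,\operatorname{ad}\mathcal E)\to H^1(D^\times,\operatorname{ad}\mathcal E)\ \text{ is onto},\qquad H^2(X^\times,\operatorname{ad}\mathcal E)=0. \tag{2.1}$$

**Step 2: patching.** Let $Q_n$ be the $n$-th infinitesimal neighbourhood of the vertex, and put $\tilde Q_n=\tilde Q\times_QQ_n$. We construct compatible $G$-bundles $P_n$ on $X^\times\times Q_n$, starting from $P_0=\mathcal E$, together with compatible isomorphisms $P_n\cong P_{\rm loc}$ over $D^\times\times Q_n$.

Given $P_n$, the vanishing in (2.1) lets us lift it to $X^\times\times Q_{n+1}$. Over $D^\times$ this lift differs from $P_{\rm loc}$ by a class in $H^1(D^\times,\operatorname{ad}\mathcal E)$, tensored with the ideal of $Q_n$ in $Q_{n+1}$. By the surjectivity in (2.1) we can change the lift so that this class vanishes. The isomorphism then lifts as well.

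By formal gluing [A2, 2.6], the sheaves $\operatorname{ad}P_n$ and $\mathcal A$ patch to compatible coherent sheaves of Lie algebras on $X\times W\times\tilde Q_n$. They are flat over $W\times\tilde Q_n$.

Let $B$ be the spectrum of the completion of $\Lambda\otimes\mathbb C[Q]$ along $W\times0$. It is normal and irreducible. The scheme $\tilde B=B\times_Q\tilde Q$ is regular and proper over $B$, with exceptional divisor $\Delta=W\times Y$. Grothendieck's existence theorem gives a coherent sheaf of Lie algebras $\mathcal V$ on $X\times\tilde B$, flat over $\tilde B$, which induces the sheaves just constructed.

**Step 3: the map to $M$.** By Lemma 1.1, the fibre of $\mathcal V$ at a point of $\Delta$ over $(E,x)$ is a subsheaf of $\operatorname{ad}E$ of colength $2h$, with quotient supported at $x$. It is stable and has $c_2=c$. Every point of $\tilde B$ specializes to $\Delta$, so all fibres are stable, and we obtain a morphism $\tilde B\to\mathcal G$.

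Every closed point of $X\times\tilde B$ lies on $X\times\Delta$. At such a point the completed stalk of $\mathcal V$ comes from the $\operatorname{ad}P_n$ or from $\mathcal A$. Hence $\mathcal V$ is a bundle of Lie algebras with fibre $\mathfrak g$ away from $\Gamma\times Y$, a set of codimension 3.

The associated torsor for the finite group $\operatorname{Aut}(\mathfrak g)/G$ extends to $X\times\tilde B$ by purity. It is trivial on $X\times\Delta$, because $\mathcal E$ is a $G$-bundle. It is therefore trivial, as $X\times\tilde B$ is proper over the complete base $B$. So over $\tilde B\setminus\Delta$ the sheaf $\mathcal V$ is the adjoint bundle of a family of ad-stable $G$-bundles. This family maps to a single component of $\operatorname{Bun}(c)$. Let $M$ be its compactification.

The composite $\tilde B\to\mathcal G\to U$ contracts the fibres of $\Delta\to W$, since the type is constant on them. So it factors through $B$. Since $B$ is normal and $M$ is finite over $U$, it lifts to a morphism
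$$f:B\to M.$$
The type is also constant on the connected fibres of $W\to\Sigma$. Hence $f|_W$ descends to a morphism $\iota:\Sigma\to M$, which satisfies (1).

**Step 4: the local ring.** Fix $q=(E,x)$ and a point $w\in W$ over it. Let $p=\iota(q)$, and let $u$ be the image of $p$ in $U$. Choose a smooth subvariety of $W$ through $w$ which is étale over $\Sigma$. Then $f$ gives a homomorphism
$$\hat{\mathcal O}_{M,p}\to\hat{\mathcal O}_{\Sigma\times Q,(q,0)}. \tag{2.3}$$
Both rings have dimension $c-2d$, and the first is a domain. So (2.3) is an isomorphism provided it is surjective. For this it suffices that $df$ be injective on the tangent space
$$H^1(X,\operatorname{ad}E)\oplus T_xX\oplus\mathfrak g .$$

A function on the formal completion of $\mathcal G$ along $\gamma^{-1}(u)$ defines an element of $\hat{\mathcal O}_{U,u}$, and hence of $\hat{\mathcal O}_{M,p}$. We use two kinds of such functions. Note that every sheaf in $\gamma^{-1}(u)$ is a subsheaf of $\operatorname{ad}E$ of colength $2h$ at $x$. Take $n$ so large that $\operatorname{ad}E$ is stable on every smooth curve in $|nH|$ [HL, 7.3.5], and that $H^1(\mathfrak m_x\otimes\operatorname{ad}E(nH))=0$.

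*Restriction to a curve.* Let $C\in|nH|$ be smooth with $x\notin C$. Restriction to $C$ maps the completion of $\mathcal G$ along $\gamma^{-1}(u)$ to the completion, at one point, of a moduli space of stable bundles on $C$. Coordinates at that point give functions of the first kind.

On our family the restriction to $C$ is given by the bundles $\operatorname{ad}P_n$. The differential of these functions is therefore
$$(a,v,\xi)\mapsto\big(a+\lambda(\xi)\big)\big|_C\ \in\ H^1(C,\operatorname{ad}E)\subset H^1(C,\mathcal End(\operatorname{ad}E)). \tag{2.4}$$
Here $\lambda(\xi)\in H^1(X\setminus x,\operatorname{ad}E)$ is the Kodaira–Spencer class of $P_1$. Its principal part in $H^2_x(\operatorname{ad}E)$ is $\xi/z_1z_2$.

Such principal parts form the socle $\operatorname{ad}E_x\otimes\bigwedge^2T_xX$ of $H^2_x(\operatorname{ad}E)$. The classes in $H^1(X\setminus x,\operatorname{ad}E)$ with principal part in the socle form the middle term of the exact sequence
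$$0\to H^1(X,\operatorname{ad}E)\to\operatorname{Ext}^1(\mathfrak m_x,\operatorname{ad}E)\to\operatorname{ad}E_x\otimes\textstyle\bigwedge^2T_xX\to0. \tag{2.5}$$
Restriction to $C$ is injective on this middle term, because
$$\operatorname{Ext}^1(\mathfrak m_x,\operatorname{ad}E(-C))=H^1(\mathfrak m_x\otimes\operatorname{ad}E(C))^*=0.$$
So the kernel of (2.4) is exactly $T_xX$.

*Position of the singular point.* Let $0\ne v\in T_xX$. Choose a pencil $\{C_t\}$ in $|nH|$ such that $x$ is not a base point, $C_0$ is smooth and contains $x$, and $dt(v)\neq0$. By Faltings's criterion for semistability [Fa], there is a nonzero bundle $F$ on $C_0$ with $H^*(C_0,\operatorname{ad}E\otimes F)=0$. Extend $F$ to the family $C_t$ over $\mathbb C[[t]]$.

Let $\mathcal V'$ be a sheaf in $\gamma^{-1}(u)$. The complex $R\Gamma(C_t,\operatorname{ad}E\otimes F)$ is acyclic. Hence the determinant of $R\Gamma(C_t,\mathcal V'\otimes F)$ vanishes at $t=0$ to order exactly $\ell=2h\operatorname{rk}F$.

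Now let $\mathcal V'$ vary in the formal neighbourhood of $\gamma^{-1}(u)$. By Weierstrass preparation, the divisor of this determinant is defined by a unique polynomial
$$t^\ell+a_1t^{\ell-1}+\dots+a_\ell .$$
The polynomial does not depend on the choice of a local universal sheaf, so $a_1$ is a function on the whole formal neighbourhood.

On $\Delta$, with $E$ fixed and the singular point $x'$ moving near $x$, the divisor is $\ell\cdot\{t=t(x')\}$. Thus $a_1(\iota(E,x'))=-\ell\,t(x')$, and $da_1$ does not vanish on $v$.

This proves that $df$ is injective, so (2.3) is an isomorphism. Formally isomorphic analytic germs are isomorphic [A1]. Moreover $\iota$ is a local isomorphism onto the singular locus, as this holds formally. This gives (2).

**Step 5: the conormal bundle.** By Step 4, the differential of $f$ normal to $W$ gives isomorphisms
$$\theta_w:\mathfrak g\to T_pM/d\iota(T_q\Sigma)=\mathcal N_q^\vee,$$
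which together form an isomorphism of vector bundles on $W$. The frame $w$ identifies $\mathfrak g$ with $\operatorname{ad}E_x\otimes\bigwedge^2T_xX$, by $\xi\mapsto\xi/z_1z_2$.

Compose $\theta_w$ with the differential of restriction to $C$, taken modulo the image of $H^1(X,\operatorname{ad}E)$. By (2.4), the result is the injective map on $\operatorname{ad}E_x\otimes\bigwedge^2T_xX$ induced by (2.5). That map does not involve $w$. Hence, under our identification, $\theta_w$ depends only on $q$, and $\theta$ descends to $\Sigma$. We get $\mathcal N^\vee\cong\operatorname{ad}\mathcal E\otimes\bigwedge^2T_X$. Since $K_X$ is trivial and $\operatorname{ad}\mathcal E$ is self-dual, this is (3). ∎

## 3. Irreducible Symplectic Varieties

From now on $c\ge c_0$, and $M$ is a variety given by Theorem 2.1. Such an $M$ exists for $c=2hk$ and every large $k$. By a *slice* we mean a surface $S=\{E\}\times X\subset\Sigma$.

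We use the decomposition theorem [HP, Theorem 1.5]. It says that a normal projective klt variety with numerically trivial canonical class has a finite cover, étale in codimension one, which is a product of an abelian variety, irreducible Calabi–Yau varieties and irreducible symplectic varieties.

**Theorem 3.1.** *$M$ is an irreducible symplectic variety of dimension $c-2\dim\mathfrak g$, with terminal singularities. Its singular locus has codimension $2h-2$, and has a component along which the generic transversal singularity is $Q$.*

*Proof.* In view of Proposition 1.4 and Theorem 2.1, only irreducibility remains. Let $M'\to M$ be a cover as in the decomposition theorem. We show that $M'$ has just one factor.

The cover is étale over the smooth locus of $M$. By §1.1, near a point over $\iota(\Sigma)$ it is therefore either an isomorphism or, in type $C_n$, the double cover $\Sigma\times\mathbb C^{2n}\to\Sigma\times Q$. Let $\Sigma'$ be a connected component of $(\Sigma\times_MM')_{\rm red}$, with its map $\iota':\Sigma'\to M'$. Then $\Sigma'$ is finite and étale over $\Sigma$, and there is an exact sequence of vector bundles
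$$0\to\mathcal N'\to\iota'^*\Omega_{M'}\to\Omega_{\Sigma'}\to0 .$$
The pull-back of $\mathcal N\cong\operatorname{ad}\mathcal E$ to $\Sigma'$ is $\mathcal N'$ in the first case and $S^2\mathcal N'$ in the second.

As $X$ is simply connected, $\Sigma'$ is covered by isomorphic lifts $S$ of slices. On such a lift,
$$\Omega_{\Sigma'}|_S=(T_E^*N\otimes\mathcal O_X)\oplus\Omega_X .$$
The bundle $\mathcal N'|_S$ has slope 0 and rank at least 4. It is stable, because either it or its symmetric square is $\operatorname{ad}E$. The bundles $\mathcal O_X$ and $\Omega_X$ are stable of slope 0 and have smaller rank. So
$$\operatorname{Hom}(\mathcal N'|_S,\Omega_{\Sigma'}|_S)=0 .$$

It follows that the projectors of $\iota'^*\Omega_{M'}$ defined by the factors of $M'$ all preserve $\mathcal N'$. Each acts on the simple bundle $\mathcal N'|_S$ as 0 or 1, so exactly one of them acts as the identity. Let $M_1$ be the corresponding factor, which is independent of $S$ by connectedness. Write $M'=M_1\times M_2$ and $\iota'^*\Omega_{M'}=\Omega_1\oplus\Omega_2$. Then
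$$\mathcal N'\subset\Omega_1,\qquad \Omega_{\Sigma'}=(\Omega_1/\mathcal N')\oplus\Omega_2 .$$

Let $\mathcal F\cong\Omega_2^\vee$ be the corresponding direct summand of $T_{\Sigma'}$. Its sections annihilate all functions pulled back from $M_1$. Since $\Omega_1$ is pulled back from $M_1$, the formula
$$\nabla_v(\varphi\otimes\alpha)=v(\varphi)\otimes\alpha,\qquad v\in\mathcal F,\quad\varphi\in\mathcal O_{\Sigma'},\quad\alpha\in\Omega_{M_1},$$
defines a partial connection on $\Omega_1$ along $\mathcal F$. The map $\Omega_1\to\Omega_{\Sigma'}$ carries $\nabla_v$ to the Lie derivative along $v$, so its kernel $\mathcal N'$ is preserved.

Thus $\mathcal N'$, and with it $\operatorname{ad}\mathcal E$, has a partial connection along $\mathcal F$. This means that the Atiyah class of $\operatorname{ad}\mathcal E$ maps to zero in $H^1(\Sigma',\mathcal End(\operatorname{ad}\mathcal E)\otimes\mathcal F^\vee)$.

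Restrict to $S$. There are no nonzero maps between $\mathcal O_X$ and $T_X$ in either direction, and $T_X$ is simple. Hence $\mathcal F|_S$ is the sum of $F_0\otimes\mathcal O_X$, for a subspace $F_0\subset T_EN$, and of either $0$ or $T_X$.

The component of the Atiyah class along $T_EN$ is the Kodaira–Spencer map
$$T_EN=H^1(\operatorname{ad}E)\to H^1(\mathcal End(\operatorname{ad}E)).$$
This is injective, so $F_0=0$. The component along $T_X$ is the Atiyah class of $\operatorname{ad}E$, which is nonzero since $c_2(\operatorname{ad}E)=c-2h\neq0$. Therefore $\mathcal F=0$, and $M_2$ is a point.

So $M'=M_1$. It is not an abelian variety, because a trivial bundle on $S$ cannot contain $\mathcal N'|_S$. It is not Calabi–Yau, because it has dimension greater than 2 and carries a nonzero 2-form. Hence $M'$ is irreducible symplectic.

Finally, any finite cover of $M$ étale in codimension one is dominated by such a cover of $M'$. Its reflexive forms are therefore polynomials in $\tau$. ∎

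By Theorem 2.1, $\iota$ embeds each slice $S\cong X$ in the smooth part of $\operatorname{Sing}M$, with trivial normal bundle there. We regard $S$ as a surface in $M$.

**Theorem 3.2.** *Suppose that $\mathfrak g$ is not of type A and that $\operatorname{Pic}X=\mathbb Z$. Then:*

1. *$M$ is $\mathbb Q$-factorial, and is not birational to any smooth projective symplectic variety.*
2. *Restriction to $S$ is an isomorphism of Hodge structures $H^2(M,\mathbb Q)\cong H^2(X,\mathbb Q)$. It takes the Beauville–Bogomolov form to a multiple of the intersection form. In particular $b_2(M)=22$.*
3. *Every small deformation of $M$ is locally trivial and contains a deformation of $S$. This gives an isomorphism $\operatorname{Def}(M)\cong\operatorname{Def}(X)$.*

*Proof.* The set $\iota(\Sigma)$ is open in $\operatorname{Sing}M$. Its blow-up in a Zariski neighbourhood is smooth, and the exceptional divisor is a bundle with fibre $Y$. Since $M$ is terminal and $\operatorname{Pic}Y=\mathbb Z$, this blow-up is an extremal divisorial contraction. Thus $M$ is $\mathbb Q$-factorial along $\iota(\Sigma)$ [KM, 3.18].

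Let $\hat M\to M$ be a small projective $\mathbb Q$-factorialization [BCHM]. It is an isomorphism near $\iota(\Sigma)$, and $\hat M$ is again a terminal irreducible symplectic variety.

We use the local Torelli theorem [BL, §§4–5]. The locally trivial deformations $\hat M_t$ of $\hat M$ have a smooth base. The groups $H^2(\hat M_t,\mathbb Q)$ form a local system of pure Hodge structures with $h^{2,0}=1$. The period map $t\mapsto[\sigma_t]$ is a local isomorphism onto the quadric defined by the Beauville–Bogomolov form, which is nondegenerate of rank at least 3.

By local triviality, the singular loci of the $\hat M_t$ form a smooth family near $S$. The normal bundle of $S$ in $\operatorname{Sing}\hat M$ is trivial, so its $H^1$ vanishes. By Kodaira's stability theorem [Ko], $S$ extends to a family of K3 surfaces $S_t\subset\hat M_t$. Consequently the restriction map
$$r:H^2(\hat M,\mathbb Q)\to H^2(S,\mathbb Q)$$
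is a morphism of Hodge structures for every small $t$.

The map $r$ is nonzero on an ample class, so its kernel is a proper sub-Hodge structure for every $t$. Such a substructure either contains $\sigma_t$ after complexification or is orthogonal to it. For a fixed nonzero proper subspace, neither condition holds on an open subset of the quadric. Hence $r$ is injective.

Now take $t=0$. The image of $r$ is a sub-Hodge structure containing $H^{2,0}(X)$, so it contains the transcendental lattice. It also contains an ample class. Since $X$ has Picard number one, $r$ is bijective.

It follows that $\hat M$ has Picard number one. So $\hat M=M$, and $M$ is $\mathbb Q$-factorial. A birational map from $M$ to a smooth projective symplectic variety would be an isomorphism in codimension one, both being terminal with trivial canonical class. As the Picard number is one, it would be an isomorphism. This is impossible because $M$ is singular, and (1) follows.

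Next, $r(\sigma_t)$ is the period of $S_t$. So $r$ carries an open subset of the period quadric of $M$ into that of $X$. The two quadrics therefore correspond, which completes (2).

By the local Torelli theorems for $M$ and for $X$, the map $t\mapsto S_t$ identifies the locally trivial deformation space of $M$ with $\operatorname{Def}(X)$. Every flat deformation of a projective $\mathbb Q$-factorial terminal symplectic variety is locally trivial [N]. This proves (3). ∎

**Corollary 3.3.** *Let $\mathfrak g$ be a simple Lie algebra not of type A. For every large $k$ there is a $\mathbb Q$-factorial terminal irreducible symplectic variety of dimension $2hk-2\dim\mathfrak g$, with $b_2=22$, which has the minimal nilpotent orbit closure of $\mathfrak g$ as a transversal singularity.* ∎

Locally trivial deformations preserve $b_2$ and the singularities. For a generic polarization, the $\mathbb Q$-factorial terminal models of dimension at least 4 obtained from sheaves on K3 or abelian surfaces have $b_2=7$, $8$, $23$ or $24$ [PR2]. So none of them is deformation equivalent to a variety of Corollary 3.3. Outside type C, the cone $Q$ is singular with simply connected smooth locus, so it is not a quotient singularity. In these types our varieties are not deformations of orbifolds either.

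*Remark.* Type A is excluded from Theorem 3.2 because $Q$ then has a small resolution. The theorems apply to the components produced in §2, for any topological type of $G$-bundle. We do not prove that these are the only components of $\operatorname{Bun}(c)$, nor that the smooth locus of $M$ is simply connected.
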